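\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Fr}{\operatorname{Fr}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

\title{Higher Torsion of Contact Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

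\begin{document}

\maketitle

\begin{abstract}
Using higher torsion, we prove that the contactomorphism group of every closed contact manifold of dimension at least $7$ has an element of infinite order in $\pi_{4k-1}$ for every $k\geq 1$. These elements are supported in a Darboux chart and still have infinite order in the diffeomorphism group. We also prove that the identity component of the contactomorphism group of the standard $5$-sphere is not homotopy equivalent to a finite complex. Consequently the contactomorphism group of the standard $S^{2n-1}$ retracts to $U(n)$ only for $n\leq 2$.
\end{abstract}

\tableofcontents

\section{Introduction}

Higher torsion can tell apart smooth bundles that are isomorphic as topological bundles. With constant coefficients it consists of classes $\tau_k(E)\in H^{4k}(B;\R)$, $k\geq 1$, defined for a smooth bundle $E\to B$ whose monodromy acts unipotently on the homology of the fiber. Igusa and Klein constructed these classes by Morse theory \cite{IgusaBook}, and Dwyer, Weiss, and Williams by homotopy theory \cite{DWW}. The two constructions are compared in \cite{BDKW} and by Ohrt \cite{Ohrt}. The basic application is to detect the exotic disc bundles of Farrell and Hsiang \cite{FH}, who showed that in the concordance stable range $\pi_jB\Diff_\partial(D^{2n-1})\otimes\Q$ is $\Q$ for $j=4k>0$ and zero otherwise.

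One would like to know which geometric structures such exotic bundles can carry. Their fibers have odd dimension, so the first candidate is a contact structure. This is a question about the homotopy type of the contactomorphism group $\Cont(M,\xi)$. For the standard $3$-sphere, Eliashberg and Mishachev \cite{EM3} proved the contact analogue of the Smale conjecture, $\Cont(S^3)\simeq U(2)$. In higher dimensions Casals and Sp\'a\v{c}il \cite{CS} showed that $U(n)\to\Cont(S^{2n-1})$ is injective on homotopy groups. Casals, Keating, and Smith \cite{CKS} realized exotic diffeomorphisms by symplectomorphisms and contactomorphisms, but for overtwisted structures rather than the standard ones. Single pseudoisotopies and $h$-cobordisms were made symplectic by Cieliebak and Eliashberg \cite[Chapter 14]{CE} and by Courte \cite{Courte}. Stable $h$-cobordism theory and higher torsion have been applied to Legendrian submanifolds in \cite{EG} and \cite{AIS}.

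Our main result holds for every contact structure and has no stable range:

\begin{Theorem}\label{main}
Let $(M,\xi)$ be a closed contact manifold of dimension at least $7$, and let $k\geq 1$. There is an element of $\pi_{4k-1}\Cont(M,\xi)$, supported in any given Darboux chart, whose clutching bundle $E\to S^{4k}$ has
$$\tau_k(E)\neq 0.$$
In particular this element has infinite order, even in $\pi_{4k-1}\Diff(M)$.
\end{Theorem}

By the Alexander trick these contact bundles are trivial as topological bundles. From the Milnor--Moore theorem \cite{MM} and the calculation of Farrell and Hsiang we obtain:

\begin{Corollary}
Let $n\geq 4$.
\begin{enumerate}
\item For every closed contact manifold $(M^{2n-1},\xi)$, the identity component of $\Cont(M,\xi)$ has non-zero rational homology in infinitely many degrees. So it is not homotopy equivalent to a Lie group or to any finite-dimensional complex.
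\item The inclusion $\Cont_c(\R^{2n-1})\to\Diff_c(\R^{2n-1})$ of compactly supported groups is surjective on rational homotopy groups in the concordance stable range.
\end{enumerate}
\end{Corollary}

We do not know whether Theorem \ref{main} holds in dimension $5$. There we prove a weaker statement, which is enough to decide the contact Smale problem:

\begin{Theorem}\label{five}
The inclusion $U(3)\to\Cont(S^5)$ is not surjective on rational homotopy groups, and the identity component of $\Cont(S^5)$ is not homotopy equivalent to a finite complex. Hence $U(n)\to\Cont(S^{2n-1})$ is a homotopy equivalence if and only if $n\leq 2$.
\end{Theorem}

Eliashberg and Kragh have announced constructions of families of Legendrians and contactomorphisms from stable $h$-cobordism spaces. We have not seen the details, so there may be an overlap with Theorem \ref{main} when $\dim M$ is large compared with $k$. Diffeomorphism groups outside the stable range have been studied by embedding calculus, see for example \cite{KRW}, and we claim no novelty for consequences that concern $\Diff(M)$ alone.

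The proof has two steps. First we construct a nonlinear circle action on a Liouville domain that is deformation equivalent to the standard $6$-ball. The torsion of its Borel construction follows from additivity and the value of higher torsion on circle bundles, and it is non-zero in every degree. This does not yet give homotopy classes, because the vertical tangent bundle is non-trivial. In the second step we remove the handles of the domain and reattach them to a \emph{trivial} ball bundle. For this we need families of contact embeddings with arbitrarily many parameters in the fixed space $\R^7$. We first find them equivariantly for cyclic groups of large prime order, and then use finite generation of homotopy groups to pass to the circle.

\textbf{Outline:} Section \ref{torsion} collects the properties of higher torsion and reduces Theorem \ref{main} to a statement about bundles of Liouville balls. Section \ref{action} constructs the circle action. Theorem \ref{main} is proved in Section \ref{untwist} and Theorem \ref{five} in Section \ref{dimfive}. The appendix proves two lemmas from homotopy theory.

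\textbf{Conventions:} Contact structures are cooriented, and contactomorphisms preserve the coorientation. Spheres and Euclidean spaces carry their standard contact structures. Families are smooth, and homotopy types are weak homotopy types. We write $\T$ for the circle group, $\Z_m\subset\T$ for the subgroup of order $m$, and $\C_w$ for the representation of weight $w$. For a Hermitian line bundle $L\to B$ and a $\T$-space $F$ we put $F_L=S(L)\times_\T F$ and $x=c_1(L)$.

\section{Higher torsion and contact structures}
\label{torsion}

\subsection{The torsion classes}

We use Igusa--Klein torsion with constant coefficients; our $\tau_k$ is Igusa's $\tau_{2k}$. It is defined for unipotent smooth bundles over compact manifolds whose fibers are compact oriented manifolds, possibly with corners. In all bundles below the monodromy acts trivially on homology. We need the following facts, see \cite{IgusaBook} and \cite[\S\S4--5]{IgusaAxioms}.

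\begin{Proposition}[Igusa]
The classes $\tau_k$ have these properties.
\begin{enumerate}
\item[(T1)] They are natural under pull-back. In particular they vanish on trivial bundles, and they define classes on classifying spaces.
\item[(T2)] If $E=E_1\cup E_2$ is glued along a codimension zero subbundle $E_0$ of the vertical boundaries of $E_1$ and $E_2$, then $\tau_k(E)=\tau_k(E_1)+\tau_k(E_2)-\tau_k(E_0)$.
\item[(T3)] If $\nu$ is an oriented vector bundle over $E$, then $\tau_k(D(\nu))=\tau_k(E)$. In particular linear disc bundles over $B$ have zero torsion.
\item[(T4)] There is a constant $\gamma_k\neq 0$ with $\tau_k(S(L))=\gamma_k\,c_1(L)^{2k}$ for every complex line bundle $L$.
\item[(T5)] If the fibers are closed and of even dimension, then $\tau_k(E)$ is a universal multiple of the transfer of the degree $4k$ part of $ch(T^vE\otimes\C)$.
\end{enumerate}
\end{Proposition}

\begin{Lemma}\label{boundary}
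Let $X\to B$ be an oriented smooth bundle of even-dimensional discs, and let $V\to B$ be its vertical tangent bundle along a section. Then
$$\tau_k(\partial X)=2\tau_k(X)+\tau_k(S(V)).$$
\end{Lemma}

\begin{proof}
By (T2) the fiber-wise double of $X$ has torsion $2\tau_k(X)-\tau_k(\partial X)$. Its vertical tangent bundle is stably the pull-back of $V$, so by (T5) this class depends only on $V$. For $X=D(V)$ it equals $-\tau_k(S(V))$.
\end{proof}

\subsection{The group of a Darboux chart}

Give $\R^{2n-1}=\C^{n-1}\times\R$ the contact form $dt+\frac12\sum(q_j\,dp_j-p_j\,dq_j)$. The maps
$$(w,t)\mapsto(\sqrt c\,w,\;ct+d),\qquad c>0,$$
are contactomorphisms, which we call dilations. Let $Q=\{|w|<1,\ 0<t<1\}$, and let $G$ be the group of compactly supported contactomorphisms of $Q$. Using dilations, one sees that $\bar Q$ embeds in every Darboux chart and that $G\to\Cont_c(\R^{2n-1})$ is a homotopy equivalence.

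A map $B\to BG$ and an embedding $\bar Q\subset M$ determine a bundle with fiber $M$. By (T1) and (T2) its torsion is that of the subbundle with fiber $\bar Q$. So we get a class $\tau_k\in H^{4k}(BG;\R)$ that does not depend on $M$ or on the chart.

\begin{Lemma}\label{spherical}
The space $BG$ is a loop space. If $\tau_k\in H^{4k}(BG;\R)$ is non-zero, then it is non-zero on $\pi_{4k}BG$.
\end{Lemma}

\begin{proof}
A configuration of $r$ disjoint subintervals of $(0,1)$ gives $r$ dilations that embed $Q$ disjointly in itself, and hence a homomorphism $G^r\to G$. Thus the little intervals operad acts on the connected space $BG$, which is therefore a loop space. By (T2) the class $\tau_k$ is primitive, so it vanishes on products of homology classes of positive degree. By Milnor--Moore \cite{MM}, the algebra $H_*(BG;\Q)$ is generated by the image of the Hurewicz map.
\end{proof}

Put $\CC=\Cont(S^{2n-1})$. The complement of a point in $S^{2n-1}$ is contactomorphic to $\R^{2n-1}$, so $G\subset\CC$. For a contact manifold $Y$, let $\Fr(Y)$ be the bundle of conformally symplectic frames of the contact structure. We recall a standard fact; compare \cite{CS}.

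\begin{Lemma}\label{frames}
Evaluation on a frame gives a homotopy fiber sequence $G\to\CC\to\Fr(S^{2n-1})$. Consequently $\CC\simeq U(n)\times G$ as spaces. Moreover a bundle $Y\to B$ of standard contact spheres has a reduction to $G$ if $\Fr(Y)\to B$ has a section.
\end{Lemma}

\begin{proof}
By contact isotopy extension, $\CC$ fibers over the space of germs of contact embeddings at a point, with fiber $\Cont_c(\R^{2n-1})$. In a Darboux chart, conjugation by dilations deforms a germ that fixes the origin to its conformally symplectic linear part. This gives the fiber sequence, and the last claim follows. The group $U(n)$ acts simply transitively on unitary frames, so $U(n)\to\Fr(S^{2n-1})$ is a homotopy equivalence.
\end{proof}

\subsection{Bundles of Liouville balls}

\begin{Definition}
A Liouville domain is a \emph{standard ball} if, up to diffeomorphism, it is joined to the unit ball of $\C^n$ by a path of Liouville domain structures. A \emph{bundle of standard balls} is a smooth bundle with a fiber-wise $1$-form that makes every fiber a standard ball.
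\end{Definition}

By Gray's theorem, the vertical boundary of such a bundle is a bundle of standard contact spheres with structure group $\CC$. The product of a standard ball with a disc in $\C$ is again a standard ball after rounding corners.

\begin{Proposition}\label{reduction}
Suppose that there is a bundle $X\to B$ of standard $2n$-balls with $\tau_k(X)\neq0$ whose vertical tangent bundle is trivial as a symplectic vector bundle. Then the conclusion of Theorem \ref{main} holds for this $k$ and every closed contact manifold of dimension $2n-1$.
\end{Proposition}

\begin{proof}
A frame of the contact structure at a point of $\partial X_b$ can be rescaled to a symplectic frame and completed by the Liouville and Reeb vectors. The trivialization then gives a map $\Fr(\partial X)\to B\times Sp(2n,\R)$ over $B$. On the unit ball this construction is a homotopy equivalence, so it is one on every standard ball. Hence $\Fr(\partial X)\to B$ has a section, and $\partial X$ is classified by a map to $BG$. By Lemma \ref{boundary} we have $\tau_k(\partial X)=2\tau_k(X)\neq0$. Now apply Lemma \ref{spherical}.
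\end{proof}

\section{A nonlinear circle action on the standard ball}
\label{action}

If $\T$ acts preserving a Liouville form $\lambda$, we write $\mu$ for the value of $\lambda$ on the generating vector field. An orbit in a contact type hypersurface is isotropic exactly when $\mu$ vanishes on it. Fix an integer $a\geq1$ and let
$$V=\C_{-6a}\oplus\C_2\oplus\C_3,$$
with coordinates $(z_1,z_2,z_3)$ and the radial Liouville form.

\begin{Theorem}\label{domain}
There is a standard $6$-ball $W$ with a $\T$-action preserving the Liouville form, such that:
\begin{enumerate}
\item The interior of $W$ contains the unit ball $D(V)$ as an invariant Liouville subdomain.
\item Let $A\subset S(V)$ be the compact invariant set of points whose Liouville trajectories never reach $\partial W$. Then $\mu=0$ on $A$, and $A$ is a finite union of submanifolds of dimension at most $2$.
\item For every $k\geq 1$ and every line bundle $L$,
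$$\tau_k(W_L)=\gamma_k\,(2^{2k}-1)(3^{2k}-1)\,x^{2k}.$$
\end{enumerate}
\end{Theorem}

\begin{Remark}
Building contractible $\T$-spaces from two coprime isotropy groups goes back to Conner and Floyd \cite{CF}. Our model for $W$, when $a=1$, is the Koras--Russell cubic $\{u+u^2z_1+z_2^3+z_3^2=0\}\subset\C^4$, where $u$ has weight $6$. Casals and Murphy \cite{CM} proved that this cubic is Stein deformation equivalent to $\C^3$. We construct $W$ directly and do not use their theorem. For analytic torsion, formulas like the one in part 3 were found by Bunke \cite{Bunke}.
\end{Remark}

\subsection{Round handles}

Let $T_m=T^*S^1$ with the form $r\,d\theta$ and the rotation action of weight $m$. Let $H=\R^2$ with the trivial action and the form $2p\,dq+q\,dp$, whose Liouville field is $2p\,\partial_p-q\,\partial_q$. We use four models:
\begin{align*}
R_6&=T_6\times\C_2\times\C_3, & R_2&=T_2\times H\times\C_3,\\
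R_3&=T_3\times H\times\C_2, & R_1&=T_1\times H\times H.
\end{align*}
The zeros of the Liouville field on $R_m$ form one orbit $\T/\Z_m$. Its stable manifold is the isotropic submanifold $\T/\Z_m\times\R^i$, where the index $i$ is the number of factors $H$. We also write $R_m$ for the round handle $\T/\Z_m\times D^i\times D^{5-i}$ around this orbit.

Weinstein's handle attachment \cite{Weinstein} applies to round handles \cite{Adachi}. It relies only on the neighborhood theorem for isotropic submanifolds, whose proof by Moser's argument is equivariant for compact groups. So $R_m$ can be attached equivariantly along any equivariant isotropic embedding of $\T/\Z_m\times S^{i-1}$ whose conformal symplectic normal bundle is equivariantly isomorphic to that of the model. The result has an invariant Morse--Bott Lyapunov function with one new critical circle.

\subsection{The construction}

Start with the disjoint union of $D(V)$ and $R_6$. The moment maps are
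$$\mu=-3a|z_1|^2+|z_2|^2+\tfrac32|z_3|^2\qquad\text{and}\qquad\mu=6r+|z_2|^2+\tfrac32|z_3|^2.$$
In each of the two boundaries, the zero level of $\mu$ is a copy of $S^1\times S^3$. In each zero level choose an orbit with $z_3=0$. It has isotropy group $\Z_2$ and normal representation $\C_3$. Attach $R_2$ along these two orbits. In the same way attach $R_3$ along two orbits with $z_2=0$. Call the result $W'$.

Equivariantly, $W'$ has the homotopy type of a complex made of a fixed point, an orbit $O=\T/\Z_6$, and two cylinders $\T/\Z_m\times[0,1]$, $m=2,3$, joining them. Forgetting the action, this is the circle $O$ with two discs $D_2$ and $D_3$ attached by maps of degrees $3$ and $2$, and with the centers of the discs identified. Therefore:
\begin{itemize}
\item $\pi_1W'=\Z$, generated by a loop $\sigma$ that runs out along $D_2$ and back along $D_3$;
\item $H_2(W')=\Z$, generated by $2D_2-3D_3$, and there is no higher homology.
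\end{itemize}
The circle $\T$ covers $\T/\Z_m$ with degree $m$. So the torus $(g,s)\mapsto g\sigma(s)$ represents a generator of $H_2(W')$.

Let $Z\subset\partial W'$ be the zero level of $\mu$. There are no fixed points in $\partial W'$, so $Z$ is a regular level. It is obtained by joining the two copies of $S^1\times S^3$ through a tube $S^1\times S^2\times D^1$ in each of $R_2$ and $R_3$. Hence it contains a loop that is freely homotopic to $\sigma$ in $W'$. The points of $Z$ with non-trivial isotropy have codimension $2$, so the loop can be chosen in the free part $Z^{\mathrm{free}}$.

By contact reduction, $Z^{\mathrm{free}}/\T$ is a contact $3$-manifold. Approximate the image of our loop by a Legendrian knot. Its preimage is a Legendrian torus in $\partial W'$ on which $\T$ acts freely. A neighborhood of this torus is equivariantly contactomorphic to a neighborhood of the zero section in
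$$J^1(\T\times S^1)=T^*\T\times J^1S^1.$$
This contains $\{|r|\leq\rho\}\times N$ for some $0<\rho<1$ and some neighborhood $N$ of the zero section of $J^1S^1$. Let $\kappa\subset N$ be obtained from the zero section by adding one zigzag whose action is small compared with $\rho^2$, and put $\Lambda=\T\times\kappa$.

Define $W$ by attaching $R_1$ to $W'$ along $\Lambda$ and adding a collar. Part 1 of Theorem \ref{domain} is clear. The Liouville flow multiplies $\mu$ by $e^t$, so $\mu$ vanishes on $A$. Moreover $A$ is the transverse intersection of $S(V)$ with the stable manifolds of the critical circles, and these have dimension at most $3$. This proves part 2.

\subsection{The domain is standard}

Up to homotopy, attaching $R_1$ adds a $2$-cell along $\sigma$ and a $3$-cell whose boundary is the class of $\Lambda$. So $W$ is simply connected and acyclic. It is built from handles of index at most $3$, so $\partial W$ is simply connected too. By the $h$-cobordism theorem $W\cong D^6$.

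We use the following theorem of Cieliebak and Eliashberg \cite[Chapter 14]{CE}: \emph{two flexible Weinstein structures on a domain of dimension greater than $4$ are Weinstein homotopic if their symplectic forms are homotopic through non-degenerate $2$-forms.} On $D^6$ the last condition only asks that the orientations agree. A Weinstein structure in dimension $6$ with a single critical point of index $3$ is flexible if the attaching sphere of that point is loose in the sense of Murphy \cite{Murphy}, \cite[\S7.7]{CE}. We deform $W$, non-equivariantly, to such a structure.

Let $\lambda$ be the Liouville form and $\phi$ the Lyapunov function. Near each critical circle replace them by
$$\lambda-\varepsilon\,d(\beta\,r\sin\theta)\qquad\text{and}\qquad\phi-\varepsilon\beta\cos\theta,$$
where $\beta$ is a cutoff function inside the handle that equals $1$ near the circle. Where $\beta=1$, the Liouville field on the factor $T_m$ becomes
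$$(1-\varepsilon\cos\theta)\,r\,\partial_r+\varepsilon\sin\theta\,\partial_\theta.$$
For small $\varepsilon>0$ we get a Weinstein structure. A critical circle of index $i$ is replaced by a point of index $i$ at $\theta=0$ and a point of index $i+1$ at $\theta=\pi$. The only point of index $3$ lies in $R_1$.

Along $\{r=0\}$ the Liouville field has changed only by $\varepsilon\beta\sin\theta\,\partial_\theta$. So the core $\T\times D^2$ of $R_1$ is still invariant. Its slice $\theta=0$ flows to the point of index $2$, and the rest flows to the point of index $3$. Thus the attaching circle of the point of index $2$ is $\kappa_0=\{\theta=0\}\times\kappa$. The Liouville flow gives a contact embedding of $\partial W'\setminus\kappa_0$ into a level set between the two critical points. The preimage of the attaching sphere of the point of index $3$ is $\Lambda\setminus\kappa_0$.

By the choice of $\kappa$, the product of $\{|\theta-\pi|\leq\rho,\ |r|\leq\rho\}$ with a small box around the zigzag is a loose chart for $\Lambda$. It is disjoint from $\kappa_0$. Hence the attaching sphere is loose, and $W$ is a standard ball.

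\subsection{The torsion of the Borel construction}

The bundle $(R_m)_L$ is a linear disc bundle over $(\T/\Z_m)_L=S(L^m)$. By (T3) and (T4) its torsion is $t_m=\gamma_km^{2k}x^{2k}$. Its attaching region is a linear disc bundle over $S(L^m)\times S^{i-1}$. By (T2) and (T3) this has torsion $0$, $2t_m$, $0$ for $i=0,1,2$ respectively. So attaching a handle of index $i$ changes the torsion by $(-1)^it_m$. Since $\tau_k(D(V)_L)=0$, we get
$$\tau_k(W_L)=t_6-t_2-t_3+t_1=\gamma_k(2^{2k}-1)(3^{2k}-1)x^{2k}.$$
This finishes the proof of Theorem \ref{domain}.

\section{Untwisting the tangent bundle}
\label{untwist}

\subsection{The attaching region}

In this section $a=1$. Put
$$\widehat V=V\oplus\C_1,\qquad S^7=S(\widehat V).$$
Let $\widehat W$ be the product of $W$ with a large disc in $\C_1$, with corners rounded invariantly. It is a standard $8$-ball containing $D(\widehat V)$ in its interior, and $\tau_k(\widehat W_L)=\tau_k(W_L)$ by (T3). The points of $S^7$ whose trajectories never reach $\partial\widehat W$ form the same set $A\subset S(V)\subset S^7$.

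The weights $-6,2,3,1$ of $\widehat V$ have sum zero. So the contact structure of $S^7$ has a $\T$-invariant complex volume form, and hence an invariant $SU(3)$-structure. This is the purpose of the extra factor $\C_1$.

Let $S^3=S(\C_2\oplus\C_3)$. The complement of $\{z_2=z_3=0\}$ in $S^7$ is equivariantly the product of $S^3$ with the open unit ball of $\C_{-6}\oplus\C_1$. It contains $A$, because $A\subset S(V)$ and $\mu=0$ on $A$. The projection of $A$ to $S^3$ is compact, invariant, and of measure zero, so it misses a free orbit. Let $K\subset S^3$ be the complement of a small open invariant tubular neighborhood of this orbit. Choose a closed round ball $D^4\subset\C_{-6}\oplus\C_1$ of radius slightly less than $1$, and set
$$\widehat P=K\times D^4\subset S^7,\qquad P=\widehat P\cap S(V).$$
Then $P$ is a compact invariant contact $5$-manifold with boundary, and $A$ lies in its interior. Its conformal symplectic normal bundle in $S^7$ is $P\times\C_1$. The knot exterior $K$ has the homology of a circle and is built from handles of index at most $2$.

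\subsection{Spaces of embeddings}

Identify $\R^7$ with the complement in $S^7$ of a point outside $\widehat P$, and fix a special unitary trivialization of its contact structure. We let $\T$ act \emph{trivially} on $\R^7$. Together with the Reeb fields, a special unitary trivialization of the contact structure of $\widehat P$ gives an isomorphism $T\widehat P\to f^*T\R^7$ for any map $f:\widehat P\to\R^7$.

\begin{Definition}
Let $\E$ be the space of triples consisting of a smooth embedding $f:\widehat P\to\R^7$, a special unitary trivialization $F$ of the contact structure of $\widehat P$, and a path of bundle isomorphisms from $df$ to $F$. The group $\T$ acts on $\E$ by precomposition.
\end{Definition}

The inclusion of $\widehat P$ is a point of $\E$. We need two lemmas, which are proved in the appendix.

\begin{Lemma}\label{finitetype}
Let $N$ be a compact $7$-manifold built from handles of index at most $2$. The homotopy fibers of the derivative map from $\Emb(N,\R^7)$ to the space of trivializations of $TN$ are non-empty and simply connected, and their homotopy groups are finitely generated.
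\end{Lemma}

\begin{Lemma}\label{separate}
Let $\ell$ be a prime, and let $\Z_\ell$ act freely and smoothly on a compact manifold $Y$ of dimension at most $\ell$. Then there is a smooth map $Y\to\R^3$ that is injective on every orbit.
\end{Lemma}

We write $x$ also for the class in $H^2(\E_{h\T};\Z)$ that comes from $B\T$.

\begin{Proposition}\label{nonnilpotent}
The space $\E$ is simply connected, and $x^j\neq0$ in $H^{2j}(\E_{h\T};\Q)$ for all $j\geq 1$.
\end{Proposition}

\begin{proof}
The trivializations $F$ form a space equivalent to $\operatorname{Map}(K,SU(3))$. Since $K$ is a homology circle and $SU(3)$ is $2$-connected, this space is simply connected, and its homotopy groups are finitely generated. By Lemma \ref{finitetype} the same holds for $\E$, and so for $\E_{h\T}$. Therefore $H^{2j}(\E_{h\T};\Z)$ is finitely generated.

Suppose that $x^j$ vanishes rationally. Then $mx^j=0$ for some integer $m>0$. Choose a prime $\ell>\max(m,2j+4)$ and put $\Gamma=\Z_\ell$. We will construct a $\Gamma$-equivariant map $S^{2j+1}\to\E$, where $\Gamma$ acts on $S^{2j+1}\subset\C^{j+1}$ by scalars. It induces a map $S^{2j+1}/\Gamma\to\E_{h\T}$ that pulls $x^j$ back to a generator of $H^{2j}(S^{2j+1}/\Gamma;\Z)=\Z/\ell$. This contradicts $mx^j=0$.

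As $\ell>3$, the group $\Gamma$ acts freely on $K$. The quotient $K/\Gamma$ is a connected $3$-manifold with boundary, so it is built from handles of index at most $2$. The manifold $\bar P=\widehat P/\Gamma$ is the disc bundle of a flat oriented vector bundle of rank $4$ over $K/\Gamma$. The holonomy has odd order, so $w_2=0$ and the bundle is trivial. We can therefore choose new coordinates
$$\bar P\cong K/\Gamma\times D^4,\qquad\widehat P\cong K\times D^4,$$
in which $D^4$ is the unit disc and $\Gamma$ acts only on $K$.

The $SU(3)$-structure descends to $\bar P$. It has a trivialization $\bar F$, since $\bar P$ is homotopy equivalent to a $2$-complex. By Lemma \ref{finitetype} there is an embedding $\bar f:\bar P\to\R^7$ with a path from $d\bar f$ to $\bar F$.

Let $Y$ be the quotient of $S^{2j+1}\times K$ by the diagonal action. It has dimension $2j+4$, and $\Gamma$ acts freely on it through $K$. By Lemma \ref{separate} there is a map $h:Y\to\R^3\subset\R^4$ that is injective on orbits. We scale it so that $|h|\leq\frac12$. For $u\in S^{2j+1}$, $t\in[0,1]$, and a fixed $0<\varepsilon<\frac12$, define
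$$\pi_{u,t}:\widehat P\to\bar P,\qquad\pi_{u,t}(s,v)=\big([s],\ t\,h[u,s]+(1-t+t\varepsilon)v\big).$$
Every $\pi_{u,t}$ is an immersion, and $\pi_{u,0}$ is the covering map. Since $h$ separates the points of each orbit and $Y$ is compact, all the $\pi_{u,1}$ are embeddings when $\varepsilon$ is small. Moreover $\pi_{gu,t}\circ g=\pi_{u,t}$ for $g\in\Gamma$.

Now send $u$ to the following point of $\E$. The embedding is $\bar f\circ\pi_{u,1}$, and the trivialization is the pull-back of $\bar F$. The path is $d(\bar f\circ\pi_{u,t})$ for $t$ running from $1$ to $0$, followed by the pull-back of the path from $d\bar f$ to $\bar F$. This is the required equivariant map.
\end{proof}

To pass to contact embeddings we use Gromov's $h$-principle. A \emph{formal contact embedding} is a smooth embedding $f$ together with a path of injective bundle maps from $df$ to one that pulls back the cooriented contact structure and its conformal symplectic class to those of the source. The theorem is as follows, see \cite[\S3.4.3]{Gromov} and the parametric form of \cite[Theorem 12.3.1]{EM}: \emph{if the source is a compact connected contact manifold with non-empty boundary and the codimension is at least $2$, then the inclusion of contact embeddings into formal contact embeddings is a weak equivalence.}

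\begin{Proposition}\label{embedding}
For each $k\geq1$ there are a compact connected manifold $B$, a line bundle $L\to B$ with $x^{2k}\neq0$ in rational cohomology, an invariant open neighborhood $U$ of $A$ in $S^7$, and a fiber-wise contact embedding
$$e:U_L\to B\times S^7.$$
Over one point of $B$, the embedding $e$ is the inclusion.
\end{Proposition}

\begin{proof}
Let $\G$ be the space of contact embeddings $P\to\R^7$ together with an isomorphism from $P\times\C_1$ to the conformal symplectic normal bundle. Let $\G^f$ be the corresponding space of formal contact embeddings. By the $h$-principle, the equivariant inclusion $\G\to\G^f$ is a weak equivalence. Restriction from $\widehat P$ to $P$ is an equivariant map $\E\to\G^f$. By Proposition \ref{nonnilpotent}, the class $x^{2k}$ is therefore rationally non-zero on the component of $\G_{h\T}$ that contains the inclusion.

Choose a compact connected manifold $B$ and a map $B\to\G_{h\T}$ that detects $x^{2k}$ and passes through the inclusion. This gives $L$ and a fiber-wise contact embedding $P_L\to B\times\R^7$. Its normal bundle is identified with that of $P_L$ in $(S^7)_L$. By the neighborhood theorem for contact submanifolds \cite[\S2.5]{Geiges}, applied with parameters, the embedding extends to a neighborhood of $A_L$ in $(S^7)_L$. Since $B$ is compact, this neighborhood contains some $U_L$.
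\end{proof}

\subsection{Moving the handles}

\begin{proof}[Proof of Theorem \ref{main}]
Take $B$, $L$, $U$, and $e$ from Proposition \ref{embedding}. Choose a compact invariant codimension zero submanifold $U_0\subset U$ with $A$ in its interior.

We first shrink $\widehat W$ so that it differs from $D(\widehat V)$ only above $U_0$. For $y\in S^7\setminus A$ let $t(y)>0$ be the time at which the Liouville trajectory of $y$ reaches $\partial\widehat W$. Let $\chi:S^7\to[0,1]$ be an invariant function that equals $1$ near $A$ and has support in the interior of $U_0$. End the trajectory of each $y\in S^7\setminus A$ at time $\chi(y)t(y)$ instead. This moves $\partial\widehat W$ backwards along the flow by a smooth function, because $(1-\chi)t$ has compact support in $S^7\setminus A$. So the result $\widehat W_0$ is a standard ball that is equivariantly diffeomorphic to $\widehat W$.

Let $C$ be the union of $\widehat W_0\setminus D(\widehat V)$ with the collar $\{sy\mid y\in U_0,\ \frac12\leq s\leq1\}$. It is a compact invariant manifold with corners, and $\widehat W_0$ is obtained by gluing $C$ to $D(\widehat V)$ along this collar.

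Let $\alpha$ be the contact form of $S^7=\partial D(\widehat V)$. Choose a fiber-wise contact form $\alpha'$ for the standard contact structure on $B\times S^7$ such that $e^*\alpha'=\alpha$ near $(U_0)_L$. Over the point where $e$ is the inclusion, take $\alpha'=\alpha$. Let $D'\subset B\times\C^4$ be the bundle of star-shaped domains with boundary form $\alpha'$. Extending $e$ along the Liouville flows identifies the collar in $C_L$ with a collar in $D'$, and this preserves the Liouville forms. Gluing along the collars gives a bundle of Liouville domains
$$X=D'\cup C_L.$$
It has the following properties.
\begin{itemize}
\item One fiber is $\widehat W_0$ and $B$ is connected. So $X$ is a bundle of standard $8$-balls.
\item The inclusion $D'\subset X$ is a homotopy equivalence, and $D'\subset B\times\C^4$. So the vertical tangent bundle of $X$ is symplectically trivial.
\item Both $X$ and $(\widehat W_0)_L$ are obtained by gluing a disc bundle to the same part of the boundary of $C_L$. After rounding corners, the disc bundle is trivial for $X$ and linear for $(\widehat W_0)_L$. By (T2), (T3), and Theorem \ref{domain},
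$$\tau_k(X)=\tau_k(\widehat W_L)=\gamma_k(2^{2k}-1)(3^{2k}-1)x^{2k}\neq0.$$
\end{itemize}
For $n>4$ take the product of $X$ with $n-4$ discs. This keeps the tangent bundle trivial and does not change the torsion. Proposition \ref{reduction} now proves the theorem in every dimension $2n-1\geq7$.
\end{proof}

\section{The five-sphere}
\label{dimfive}

Now let $n=3$, so that $\CC=\Cont(S^5)\simeq U(3)\times G$. The weights of $V$ have sum $5-6a\neq 0$, and the argument of Section \ref{untwist} does not apply. Instead we let $a$ vary. Write $\CC_0$ and $G_0$ for the identity components.

\begin{Proposition}\label{dichotomy}
Either $\pi_3G$ has an element of infinite order, or there is a homomorphism $\pi_1G\to\R$ whose image is not finitely generated.
\end{Proposition}

\begin{proof}
Assume that $\pi_3G$ is a torsion group. By Lemma \ref{spherical}, $\tau_1=0$ in $H^4(BG;\R)$. All cohomology below has real coefficients.

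Let $\B=(S^5)_{h\CC_0}$ be the total space of the universal sphere bundle over $B\CC_0$, and let $\xi\to\B$ be the vertical contact structure. By Lemma \ref{frames}, the classifying map of $\xi$ fits into a fiber sequence
$$BG_0\to\B\to BU(2).$$
It has the section $BU(2)=(S^5)_{hU(3)}\to\B$. Consider
$$\tau'=\tau_1-\tau_1(S(\xi\oplus\C))\in H^4(\B),$$
where the first term is pulled back from $B\CC_0$. This class vanishes on the section and on the fiber.

The Serre spectral sequence for $H^*(\B,BU(2))$ has $E_2^{p,q}=H^p(BU(2))\otimes\widetilde H^q(BG_0)$, and $BG_0$ is simply connected. In total degree $2$ it gives
$$H^2(\B,BU(2))=H^2(BG_0)=\operatorname{Hom}(\pi_1G,\R).$$
In total degree $4$ the only non-zero terms are $E_2^{0,4}$ and $E_2^{2,2}$. Since $\tau'$ vanishes on the fiber, we have $\tau'=c_1(\xi)\,u$ for some $u\in H^2(\B,BU(2))$.

Let $L$ be the tautological line bundle over $\C P^2$, and let $W$ be the domain of Theorem \ref{domain} for the parameter $a$. The $S^5$-bundle $\partial W_L$ has structure group $\T\subset\CC_0$, and it has a section for dimension reasons. This gives a map $f:\C P^2\to\B$. Any two sections of $W_L$ are homotopic, so $f^*\xi\oplus\C\cong V_L$. Hence $f^*c_1(\xi)=(5-6a)x$. By Lemma \ref{boundary} and Theorem \ref{domain},
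$$f^*\tau'=2\tau_1(W_L)=48\gamma_1x^2,\qquad\text{so}\qquad f^*u=\frac{48\gamma_1}{5-6a}\,x.$$
We have $H_2(\B;\Z)=H_2(BU(2);\Z)\oplus\pi_1G$, and $u$ vanishes on the first summand. So the image of $u:\pi_1G\to\R$ contains $48\gamma_1/(5-6a)$ for every $a\geq1$. These numbers do not lie in a finitely generated group.
\end{proof}

The last step follows an argument of Antonelli, Burghelea, and Kahn for diffeomorphism groups \cite{ABK}.

\begin{proof}[Proof of Theorem \ref{five}]
By Proposition \ref{dichotomy}, one of $\pi_1G\otimes\Q$ and $\pi_3G\otimes\Q$ is non-zero. Since $\pi_*\CC=\pi_*U(3)\oplus\pi_*G$, this proves the first claim.

Suppose that $\CC_0$ is homotopy equivalent to a finite complex. Then its retract $G_0$ is finitely dominated, so $G_0\times S^1$ is homotopy equivalent to a finite complex \cite{Mather}. By Lemma \ref{spherical} it is a homotopy commutative $H$-space. Hubbuck \cite{Hubbuck} proved that a connected finite homotopy commutative $H$-space is homotopy equivalent to a torus. Thus $\pi_3G=0$ and $\pi_1G$ is finitely generated, which contradicts Proposition \ref{dichotomy}.

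For the final statement, the case $n=1$ is elementary, the case $n=2$ is \cite{EM3}, and the case $n\geq4$ follows from Theorem \ref{main}.
\end{proof}

\section{Appendix: Embedding and configuration spaces}

We prove the two lemmas used in Section \ref{untwist}. Both rest on standard methods.

\subsection{Proof of Lemma \ref{finitetype}}

We use the tower $T_r\Emb(N,\R^7)$ of embedding calculus \cite{Weiss}. Its first stage is the space of trivializations of $TN$. If the source has handle dimension $h$ and the target has dimension $d\geq h+3$, then the map $\Emb\to T_r\Emb$ is $(r(d-2-h)+1-h)$-connected \cite{GW,GK}. For $d=7$ and $h=2$ it is $(3r-1)$-connected. The case $r=1$ shows that the homotopy fibers in the lemma are non-empty and simply connected. It also follows that each of their homotopy groups is computed by a finite stage of the tower.

By \cite{Weiss}, a homotopy fiber of $T_r\Emb\to T_{r-1}\Emb$ is a space of sections of a fibration over the space of unordered $r$-point configurations in $N$, with prescribed values near the fat diagonal. Up to homotopy this is a section space over a finite CW pair. The fiber of the fibration is the total homotopy fiber of a cube of ordered configuration spaces of $\R^7$. It is simply connected and has finitely generated homotopy groups, by Serre's theorem. Induction over the cells shows that $\pi_i$ of the section space is finitely generated for $i\geq2$. Induction over $r$ finishes the proof. \qed

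\subsection{Proof of Lemma \ref{separate}}

Put $\Gamma=\Z_\ell$, and let $F$ be the space of injective maps $\Gamma\to\R^3$, with $\Gamma$ acting by translation. As in \cite{CL}, a map $Y\to\R^3$ that is injective on orbits is the same as an equivariant map $Y\to F$. The condition is open, so it suffices to find a continuous map. The space $F$ is simply connected. We claim that for $2\leq i<\ell$ the $\Gamma$-module $\pi_iF$ is induced from the trivial subgroup.

For $g\in\Gamma$ let $e_g$ be the endomorphism of $\pi_iF$ that forgets the point with label $g$ and adds it back far away from the others. The $e_g$ are commuting idempotents, and $\Gamma$ permutes them by conjugation. Hence
$$\pi_iF=\bigoplus_{S\subset\Gamma}M_S,$$
where $e_g$ acts on $M_S$ as zero for $g\in S$ and as the identity for $g\notin S$. The group $\Gamma$ permutes the summands as it permutes the subsets.

The product of all the $e_g$ is zero, so $M_\emptyset=0$. An element of $M_\Gamma$ dies when any one point is forgotten. Forgetting a point is a fibration with a section, and its fiber is a wedge of $\ell-1$ copies of $S^2$. So $M_\Gamma$ consists of those elements in $\pi_i$ of this wedge that die when any one sphere is collapsed. By the Hilton--Milnor theorem it is a sum of groups $\pi_iS^m$, indexed by the basic products that involve all $\ell-1$ spheres. For these $m\geq\ell$, so $M_\Gamma=0$. Since $\ell$ is prime, $\Gamma$ acts freely on the remaining subsets. This proves the claim.

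The obstructions to an equivariant map from the $\ell$-skeleton of $E\Gamma$ to $F$ lie in the groups $H^{i+1}(\Gamma;\pi_iF)$ for $2\leq i<\ell$. These vanish by the claim. Finally, $Y$ maps equivariantly to this skeleton because $\dim Y\leq\ell$. \qed

\end{document}
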